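\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\NN{\mathbb{N}}
\newcommand\E{{\mathbb E}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\pto{\overset{\mathrm{p}}{\to}}
\newcommand\cR{{\mathcal R}}
\newcommand\tc{t_{\mathrm{c}}}
\newcommand\tb{t_{\mathrm{b}}}
\newcommand\ind[1]{\mathbf{1}_{\{#1\}}}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\ER{\mathrm{ER}}
\newcommand\stray{\mathrm{stray}}

\begin{document}
\title{The extent of the subcritical phase in Achlioptas processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Riordan and Warnke proved that, for any Achlioptas process given by a size
rule, the component size distribution converges up to the time $\tb$ at which
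the susceptibility diverges. They conjectured that $\tb$ is always the
percolation threshold $\tc$.

We prove that $\tb=\tc$ for two classes of rules which include the product and
sum rules, with any number of offered edges. For these rules the convergence
theorem therefore covers the whole subcritical phase, the largest component
passes from logarithmic to linear size at $\tc$, and the critical tail is
heavier than in the Erd\H os--R\'enyi process. In general, however, the
conjecture is false: we give a size rule choosing between two edges for which
$\tb<\tc$, and an $\ell$-vertex example for every $\ell\ge3$. We also give a
size rule for which convergence itself fails before $\tc$.
\end{abstract}

\section{Introduction}
An \emph{Achlioptas process} builds a graph on $n$ vertices one edge at a time.
It starts with no edges; in each step two random potential edges are offered,
and a rule decides which one to keep. We study \emph{size rules}, which see only
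the sizes of the components involved. The best known are the \emph{product rule}
and the \emph{sum rule}, which keep the edge minimizing the product or the sum
of the two sizes. More generally, an \emph{$\ell$-vertex size rule} $\cR$ is
shown the sizes $c_1,\dots,c_\ell$ of the components containing independent
uniformly random vertices $v_1,\dots,v_\ell$. It then adds one edge $v_iv_j$,
where $\{i,j\}$ is a function of $(c_1,\dots,c_\ell)$. If $\ell=2r$ and the edge
added is always one of $e_i=v_{2i-1}v_{2i}$, $1\le i\le r$, we speak of an
\emph{$r$-edge rule}. We write $G_i=G_i^{\cR}$ for the graph after $i$ steps,
round step numbers down, and use \emph{whp} for `with probability tending to $1$
as $n\to\infty$'.

Let $N_k(G)$ and $N_{\ge k}(G)$ count the vertices of $G$ in components of size
$k$ and of size at least $k$, and let $L_1(G)$ be the size of a largest
component. The \emph{susceptibility} is $S(G)=\sum_k kN_k(G)/n$. There are two
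natural critical times. The \emph{percolation threshold} $\tc$ is the supremum
of the $t$ for which $L_1(G_{tn})/n\pto0$, and the \emph{blow-up time} $\tb$ is
the supremum of the $t$ for which $S(G_{tn})$ is bounded in probability. One
always has $\tb\le\tc$.

\emph{Bounded-size} rules, which do not distinguish between sizes above some
constant, are by now well understood. For these $\tb=\tc$
\cite{BK,SW,RWsub}, and the phase transition resembles that of the
Erd\H os--R\'enyi process in fine detail~\cite{RWbs,KR}. Much less is known for
other size rules. The transition is continuous~\cite{RWcont}, contrary to what
simulations of the product rule had suggested~\cite{ADS}. Convergence to a
scaling limit is known for many rules provided that an associated system of
differential equations has a unique solution~\cite{RWde}, and relations between
critical exponents have been derived from scaling hypotheses~\cite{HD}. The main
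unconditional convergence result is the following theorem of Riordan and Warnke
(Theorem~1 of~\cite{RWsub}, with the remarks that follow it).

\begin{theorem}[\cite{RWsub}]\label{thm:RW}
For every $\ell$-vertex size rule we have $0<\tb\le1$, and there are continuous
functions $\rho_k:[0,\tb]\to[0,1]$ with $N_k(G_{tn})/n\pto\rho_k(t)$ for
$t\le\tb$. The function $s(t)=\sum_kk\rho_k(t)$ tends to infinity as
$t\nearrow\tb$. For each $t<\tb$ there are $a,C>0$ such that
$\sum_k\rho_k(t')=1$ and $\rho_k(t')\le Ce^{-ak}$ for all $t'\le t$, and such
that whp, for all $i\le tn$ and $k\ge1$,
\begin{gather*}
|N_k(G_i)-\rho_k(i/n)n|\le(\log n)^Cn^{1/2},\qquad
|S(G_i)-s(i/n)|\le(\log n)^Cn^{-1/2},\\
N_{\ge k}(G_i)\le Ce^{-ak}n .
\end{gather*}
\end{theorem}

Does this theorem describe the whole subcritical phase? Conjecture~2
of~\cite{RWsub} says that it does, namely that $\tb=\tc$ for every size rule.
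This is proved there for bounded-size, `take-it-or-leave-it' and `large-biased'
rules, in each case by finding many uniformly random edges among those added.
These classes contain neither the product rule nor the sum rule. It is also
shown there that $\tb<\tc$ is possible if the process may switch from one size
rule to another at a prescribed step.

\subsection{Main results}
Throughout, $A\le B$ denote the sizes of the components containing the two ends
of the edge that is added. A size rule is of \emph{product type} if $\ell\ge3$
and there is a constant $D$ such that always
\begin{equation}\label{eq:prod}
AB\le D\Bigl((c_1\cdots c_\ell)^{2/\ell}+\min_ic_i\cdot\max_ic_i\Bigr).
\end{equation}
The first term covers the product rule with any number $r\ge2$ of edges. The
second covers every rule that always uses a smallest offered component, such as
the rule of da Costa, Dorogovtsev, Goltsev and Mendes~\cite{dCDGM} and the
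adjacent edge rule~\cite{DM}. An $r$-edge size rule with $r\ge2$ is of
\emph{sum type} if there is an integer $D$ such that always
\begin{equation}\label{eq:sum}
B\le D\max\{c_{2i-1},c_{2i}\}\quad\text{for all $1\le i\le r$.}
\end{equation}
The sum rule has this property with $D=2$. Our first result extends
Theorem~\ref{thm:RW} to the entire subcritical phase of all these rules.

\begin{theorem}\label{thm:sharp}
Let $\cR$ be a size rule of product type or of sum type. Then $\tb=\tc$. Thus
the estimates of Theorem~\ref{thm:RW} hold for every $t<\tc$, and in particular
$L_1(G_{tn})=O(\log n)$ whp. For every $t>\tc$ there is a $\delta>0$ such that
$L_1(G_{tn})\ge\delta n$ whp. Moreover, the critical tail
$\tau_k=1-\sum_{j<k}\rho_j(\tc)$ satisfies
\begin{equation}\label{eq:crit}
\sup_k k^{\gamma}\tau_k=\infty,
\end{equation}
where $\gamma=1/(\ell-1)$ for product type and $\gamma=1/r$ for sum type.
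\end{theorem}

For bounded-size rules $\tau_k$ has order $k^{-1/2}$~\cite{RWbs}. Since
$\gamma\le1/2$, none of the rules in Theorem~\ref{thm:sharp} shares this
behaviour. For the usual product rule $\gamma=1/3$.

Some hypothesis on the rule is necessary, because the conjecture is false.

\begin{theorem}\label{thm:gap}
There is a $2$-edge size rule with $\tb<\tc$, and for every $\ell\ge3$ there is
an $\ell$-vertex size rule with $\tb<\tc$. For each of these rules there are
$t_1<t_2$ and $c,C>0$ such that, for all fixed $t\in[t_1,t_2]$ and $k\ge1$, whp
\[
ck^{-4/5}\le N_{\ge k}(G_{tn})/n\le Ck^{-1/2}.
\]
\end{theorem}

The only rule with $\ell=2$ gives the Erd\H os--R\'enyi process, so this settles
the conjecture for every $\ell$. One might still hope that the convergence
statement of Theorem~\ref{thm:RW} always extends to $\tc$, even when the tail
bounds do not. This is false as well.

\begin{theorem}\label{thm:nonconv}
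There are a $6$-vertex size rule, an integer $k$ and a time $t<\tc$ such that
$N_k(G_{tn})/n$ does not converge in probability to a constant.
\end{theorem}

The possible failures of convergence discussed in~\cite{RWpre,RWde} involve
components of linear size, whereas here there are none. We do not know whether
Theorem~\ref{thm:nonconv} holds for a $2$-edge rule, and we prove nothing about
convergence of the product and sum rules after $\tc$.

All three proofs work with subsequential limits of the process, which we
introduce in Section~\ref{sec:fluid}. Theorems~\ref{thm:sharp}, \ref{thm:gap}
and~\ref{thm:nonconv} are proved in Sections~\ref{sec:sharp}, \ref{sec:gap}
and~\ref{sec:nonconv}, respectively.

\section{Fluid limits of Achlioptas processes}\label{sec:fluid}
The idea of passing to limits along sequences of typical outcomes is taken
from~\cite{RWde}. Our rules need not be `well behaved' in the sense of that
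paper, so we also keep track of the law of $(A,B)$.

Fix a rule, and consider times $t\in[0,2]$. Let
$\rho^n_k(t)=N_k(G_{tn})/n$. Let $q^n_t$ be the law of $(A,B)$ when the $c_i$ are
independent with law $\rho^n(t)$; this is the conditional law of $(A,B)$ in the
next step. Later we sort the size vectors into finitely many kinds, and then
$q^n_t$ also records the kind. For $\varphi:\NN\to\mathbb R$ set
$\varphi(\infty)=0$ and
\[
\av{\varphi}^n_t=\sum_k\frac{\varphi(k)\rho^n_k(t)}{k},\qquad
\Delta\varphi=\varphi(A+B)-\varphi(A)-\varphi(B).
\]
Thus $n\av\varphi^n_t$ is the sum of $\varphi(|C|)$ over all components $C$. A
step changes this sum by $\Delta\varphi$, unless both ends of the edge lie in one
component. If $\varphi$ has finite support, this exception matters with
probability $O(1/n)$. So, by the Azuma--Hoeffding inequality, for each such
$\varphi$ whp
\begin{equation}\label{eq:azuma}
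\Bigl|\av\varphi^n_t-\varphi(1)-\int_0^t\E_{q^n_s}\Delta\varphi\,ds\Bigr|\le n^{-1/3}
\quad\text{for all $t\le2$.}
\end{equation}
We also use Lemma~4 of~\cite{RWcont}. It shows that for fixed $0<\beta\le1$ and
$k\ge1$, whp the following holds for all $i\le n^2$:
\begin{equation}\label{eq:giant}
N_{\ge k}(G_i)\ge\beta n\quad\Longrightarrow\quad
L_1\bigl(G_{i+\lceil4n/(\beta^{\ell-1}k)\rceil}\bigr)>\beta n/\ell^2 .
\end{equation}

Consider \eqref{eq:azuma} for the indicator function of each $k$,
\eqref{eq:giant} for each $k$ and rational $\beta$, and the estimates of
Theorem~\ref{thm:RW} for each rational $t<\tb$. These are countably many
properties, each holding whp. By a diagonal argument there are events of
probability $1-o(1)$ which imply each of them for all large $n$. We call the
outcomes in these events \emph{typical}.

Take typical outcomes for infinitely many $n$. Each $\rho^n_k$ changes by at most
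$2k/n$ per step, and $\overline\NN=\NN\cup\{\infty\}$ is compact. So along a
subsequence each $\rho^n_k$ converges uniformly to a Lipschitz function
$\rho_k$, and the measures $q^n_t\,dt$ on $[0,2]\times\overline\NN^2$ converge
weakly to a measure $q_t\,dt$. We call $(\rho,q)$ a \emph{fluid limit}. We write
$\Pr_t$ and $\E_t$ for probability and expectation under $q_t$, define
$\av\varphi_t$ as above using $\rho$, and set
\[
T_k(t)=1-\sum_{j<k}\rho_j(t),\qquad \chi_k(t)=\sum_{j\le k}T_j(t).
\]
Then $T_k$ is the limit of $N_{\ge k}/n$, so it is non-decreasing in $t$. Also,
$\chi_k$ is the mean of $\min\{c,k\}$ for a random size $c\in\overline\NN$ with
tail $T$. Hence $\chi_k/k$ is non-increasing in $k$ and is at least $T_k$.
Statements about derivatives are meant for almost every $t$.

\begin{lemma}\label{lem:fluid}
Every fluid limit has the following properties.
\begin{enumerate}
\item[(i)] If $\varphi$ has finite support, then
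\begin{equation}\label{eq:weak}
\av\varphi_t=\varphi(1)+\int_0^t\E_s\Delta\varphi\,ds .
\end{equation}
\item[(ii)] Suppose that $\sum_k\rho_k(t)=1$ for all $t<t^*$. Then on $[0,t^*)$,
$q_t$ is obtained by applying the rule to independent sizes with law $\rho(t)$,
and \eqref{eq:weak} holds for all bounded $\varphi$.
\item[(iii)] On $[0,\tb]$ the $\rho_k$ are the functions of
Theorem~\ref{thm:RW}, and $s'(t)=2\E_t(AB)$ for $t<\tb$.
\item[(iv)] If $L_1(G_{t^*n})=o(n)$ along the sequence of outcomes, then
$T_k(t)^{\ell-1}\le4/(k(t^*-t))$ for all $k$ and all $t<t^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{eq:azuma}, since $\Delta\varphi$ is continuous on
$\overline\NN^2$. In (ii) we have $\rho^n(t)\to\rho(t)$ in total variation, which
identifies $q_t$. We extend \eqref{eq:weak} by truncating $\varphi$ and using
dominated convergence. For $t<\tb$ the exponential tails allow the same for
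$\varphi(k)=k^2$, which gives (iii). If (iv) fails, pick a rational $\beta<T_k(t)$
with $4/(\beta^{\ell-1}k)<t^*-t$. Then \eqref{eq:giant} gives a component of size
$\beta n/\ell^2$ by step $t^*n$, a contradiction.
\end{proof}

\section{Rules with $\tb=\tc$}\label{sec:sharp}
Set $\alpha=1/(\ell-1)$. In this section we write $\tau_k=T_k(\tb)$ and
$\chi_k=\chi_k(\tb)$. Since $s(t)=\sum_kT_k(t)$ tends to infinity as
$t\nearrow\tb$, we have
\begin{equation}\label{eq:div}
\sum_k\tau_k=\infty .
\end{equation}

Suppose that for some $t^*\in(\tb,2]$ there is no $\delta>0$ with
$L_1(G_{t^*n})\ge\delta n$ whp. Then there are typical outcomes, for infinitely
many $n$, along which $L_1(G_{t^*n})=o(n)$. By Lemma~\ref{lem:fluid}(iv) we
obtain a fluid limit and a constant $M$ with
\begin{equation}\label{eq:nogiant}
\sum_k\rho_k(t)=1\ \text{ for all $t<t^*$,}\qquad
\tau_k\le Mk^{-\alpha}\ \text{ for all $k$.}
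\end{equation}
So, to prove Theorem~\ref{thm:sharp}, it suffices to establish \eqref{eq:crit},
with $\tb$ in place of $\tc$, and to rule out \eqref{eq:nogiant}.

\subsection{Rules of product type}
Here both tasks are accomplished by one lemma. The point is that a tail of
order $k^{-\alpha}$ makes the equation for the susceptibility almost linear.

\begin{lemma}\label{lem:prod}
For a rule of product type, $\sup_kk^\alpha\tau_k=\infty$.
\end{lemma}
\begin{proof}
Suppose that $\tau_k\le Mk^{-\alpha}$ for all $k$. Fix $t<\tb$, write $s=s(t)\ge1$
and $X=s^{1/(1-\alpha)}$, and let the $c_i$ be independent with law $\rho(t)$. We
use $T_k(t)\le Mk^{-\alpha}$ for $k\le X$, and $T_k(t)\le s/k$ for $k>X$. The
implicit constants below do not depend on $t$.

Let $p=2/\ell$. Since $\ell\ge3$ we have $\alpha<p<1$, so
\[
\E c_1^p\le\sum_kk^{p-1}T_k(t)=O\bigl(X^{p-\alpha}+sX^{p-1}\bigr)=O(X^{p-\alpha}).
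\]
As $\ell(p-\alpha)=1-\alpha$, this gives $\E(c_1\cdots c_\ell)^{2/\ell}=O(s)$.
Next, $s^{\ell-1}=X^{\ell-2}$, so
\[
\E\min_{i\ge2}c_i=\sum_kT_k(t)^{\ell-1}
=O\bigl(1+\log X+s^{\ell-1}X^{2-\ell}\bigr)=O(1+\log s).
\]
Since $\min_ic_i\cdot\max_ic_i\le\sum_ic_i\min_{j\ne i}c_j$, it follows from
\eqref{eq:prod} and Lemma~\ref{lem:fluid}(iii) that $s'=O(s(1+\log s))$. Hence
$\log(1+\log s)$ has bounded derivative on $[0,\tb)$, contradicting
$s(t)\to\infty$.
\end{proof}

\subsection{Rules of sum type}
For these rules a component of size about $k$ grows at a relative rate
comparable to
\[
\lambda_k=\chi_k\tau_k^{r-1}.
\]
We first show that the susceptibility can only blow up if these rates tend to
infinity. We then show that such rates force a giant component.

Both steps use $U_k(t)=1-\av{\min\{\cdot,k\}}_t$. As long as $\sum_j\rho_j(t)=1$,
this is the mean of $(1-k/c)_+$, and Lemma~\ref{lem:fluid}(ii) gives
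\begin{equation}\label{eq:U}
\tfrac12T_{2k}\le U_k\le T_k,\qquad
k\,\Pr_t(A\ge k)\le U_k'\le\E_t\bigl(\min\{A,k\}\ind{B>k/2}\bigr).
\end{equation}

\begin{lemma}\label{lem:rates}
For a rule of sum type, $\lambda_k\to\infty$. In particular,
$\sup_kk^{1/r}\tau_k=\infty$.
\end{lemma}
\begin{proof}
If $B>Dj$, then by \eqref{eq:sum} each of the $r-1$ rejected edges has an end in
a component of size greater than $j$. So for $t<\tb$ we have
$U_{2Dj}'\le2r\chi_{2Dj}\tau_j(2\tau_j)^{r-1}$, where $\chi_{2Dj}\le2D\chi_j$.
Set $d=4D$. Integrating from any $t_0<\tb$ to $\tb$, we obtain
\begin{equation}\label{eq:rec}
\tau_{dj}\le2T_j(t_0)+C(\tb-t_0)\lambda_j\tau_j\qquad\text{for all $j\ge1$,}
\end{equation}
where $C$ depends only on $r$ and $D$.

Suppose that $\lambda_k\le\Lambda$ for infinitely many $k$, and let
$\Lambda'=(1+4d)2^{r-1}(\Lambda+1)$. Choose $t_0$ so that
$C(\tb-t_0)\Lambda'\le d^{-2}/2$. The tail at time $t_0$ is exponential, so we
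can then choose $k$ with $\lambda_k\le\Lambda$ such that
$2T_j(t_0)\le(dj)^{-2}/2$ for all $j\ge k$. Let $\eta=\tau_k+k^{-2}$. We claim
that
\[
\tau_{d^ik}\le\eta d^{-2i}\qquad\text{for all $i\ge0$.}
\]
This is clear for $i=0$. If it holds up to $i$, then
$\chi_{d^ik}\le\chi_k+2dk\eta\le(1+4d)\chi_k$, and so
$\lambda_{d^ik}\le(1+4d)\chi_k\eta^{r-1}\le\Lambda'$. For $j=d^ik$, each term on
the right of \eqref{eq:rec} is therefore at most $\eta d^{-2(i+1)}/2$. This
proves the claim, which contradicts \eqref{eq:div}.

Finally, $\tau_k=O(k^{-1/r})$ would imply $\lambda_k=O(1)$.
\end{proof}

The use of $U_k$ and the Cauchy--Schwarz inequality in the next proof is adapted
from the gelation arguments of Escobedo, Mischler and Perthame~\cite{EMP} and
Fournier~\cite{F} for Smoluchowski's equation.

\begin{lemma}\label{lem:sum}
For a rule of sum type, no fluid limit satisfies \eqref{eq:nogiant} with
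$t^*>\tb$.
\end{lemma}
\begin{proof}
Suppose that one does. Fix $k$, let $t\in(\tb,t^*)$, and let $\mu_i(t)$ be the
sum of $\rho_j(t)$ over $2^ik\le j<2^{i+1}k$. Suppose that both ends of $e_1$
have sizes in this range, and that the first end of every other edge has size at
least $2^{i+1}Dk$. Then \eqref{eq:sum} forces the rule to add $e_1$. By
\eqref{eq:U} and the monotonicity of the tails,
\[
U_{2^ik}'\ge\kappa_i\mu_i^2,\qquad\text{where}\quad
\kappa_i=2^ik\,\tau_{2^{i+1}Dk}^{\,r-1}.
\]
Let $R=\sum_{i\ge0}\kappa_i^{-1/2}$, and assume for the moment that $R<\infty$.
The weighted average $V=R^{-1}\sum_i\kappa_i^{-1/2}U_{2^ik}$ is at most $T_k$. By
the Cauchy--Schwarz inequality,
\[
V'\ge\frac1R\sum_i\kappa_i^{1/2}\mu_i^2\ge\frac{(\sum_i\mu_i)^2}{R^2}
=\frac{T_k^2}{R^2}\ge\frac{(\tau_k+V)^2}{4R^2}.
\]
Integrating the derivative of $-1/(\tau_k+V)$ shows that
\begin{equation}\label{eq:time}
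t^*-\tb\le4R^2/\tau_k .
\end{equation}

It remains to choose $k$. Given $N$, let $k$ maximize
$\tau_k\min\{k^{2/3},Nk^{\alpha/2}\}$; the maximum exists by \eqref{eq:nogiant}.
By Lemma~\ref{lem:rates} the maximum value tends to infinity with $N$, and hence
so does $k$. Maximality gives $\tau_j\le\tau_k(k/j)^{2/3}$ for $j\le k$, and
$\tau_j\le\tau_k(k/j)^{\alpha/2}$ for $j\ge k$. Thus
$\chi_{2^ik}=O(\tau_kk2^{i(1-\alpha/2)})$. Writing
$\Lambda_k=\inf_{j\ge k}\lambda_j$, we deduce that
\[
\frac1{\kappa_i}\le\frac{2D\chi_{2^ik}}{2^ik\Lambda_k}
=O\bigl(2^{-i\alpha/2}\tau_k/\Lambda_k\bigr),
\]
uniformly in $i$ and $N$. So $R$ is finite, and $R^2/\tau_k=O(1/\Lambda_k)$.
This tends to $0$ as $N\to\infty$, contradicting \eqref{eq:time}.
\end{proof}

Lemmas~\ref{lem:prod}--\ref{lem:sum} complete the proof of
Theorem~\ref{thm:sharp}.

\section{Delayed percolation for size rules}\label{sec:gap}
As in the switching examples of~\cite{RWsub}, we aim for a polynomial tail that
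is heavy enough to make the susceptibility infinite, but so light that large
components are rarely forced to merge. A size rule cannot read the time, so the
tail has to be produced by the dynamics alone.

Up to a large size $K$, our rules imitate the Erd\H os--R\'enyi process. Above
$K$ they run a cascade in which components of nearly equal size merge, as in
coagulation with a diagonal kernel~\cite{BP}. We give this cascade a leak. Each
time the sizes grow by a factor of $8$, most of the vertices are diverted into
components which the rule then avoids. The fraction that continues will lie,
roughly speaking, between $8/42$ and $1/3$. It exceeds $1/8$, so the
susceptibility blows up. It is less than $8^{-1/2}$, so the diverted components
stay where they are.

\subsection{Main technical result}
Let $K$ be a large even integer, and let $K_j=8^jK$. For $i\ge-1$ set
$\eta_i=\frac1{100}(1-\frac1{i+3})$. For $i,j\ge0$ define the sets of integers
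\[
W_i=[2^iK,(1+\eta_i)2^iK],\qquad Z_j=[3K_j,3.1K_j].
\]
A pair of sizes, or an edge whose ends have these sizes, is \emph{preferred} if
\begin{itemize}
\item both sizes are less than $K$, or
\item both lie in the same $W_i$, or
\item one lies in $W_{3j}$ and the other in $W_{3j+1}$, for some $j$.
\end{itemize}
Merges of the second kind lead from $W_i$ to $W_{i+1}$. Those of the third kind
are the leak, and lead to $Z_j$. We consider the following rules, with ties
broken by index.

\medskip\noindent
\emph{The $2$-edge rule $\cR_2$.} Add the first preferred edge among $e_1,e_2$.
If there is none, add the edge whose larger component is smaller.

\medskip\noindent
\emph{The $3$-vertex rule $\cR_3$.} Add $v_1v_2$ if it is preferred. Otherwise
join the two vertices with the smallest sizes.

\medskip\noindent
\emph{The $6$-vertex rule $\cR_\sigma$}, where $\sigma=(\sigma_j)_{j\ge0}$ is a
$0/1$ sequence. This rule is needed only for Theorem~\ref{thm:nonconv}. For it,
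pairs of sizes less than $K$ whose sum is odd and at least $K$ do not count as
preferred. If for some $j$
\[
c_1\in Z_j,\quad c_2=1,\quad c_3\in Z_{j+1}\quad\text{and}\quad
c_1\not\equiv c_3+\sigma_j\pmod2,
\]
add $v_1v_2$; we call this a \emph{flip at level $j$}. Otherwise add the first
preferred edge among $e_1,e_2,e_3$. If there is none, take the three vertices
with the smallest sizes and join two whose sizes have the same parity; we call
this a \emph{fallback}.

\medskip
A step is \emph{regular} if its edge is added under the clause about preferred
edges, and \emph{stray} otherwise. In particular, flips and fallbacks are stray.

\begin{theorem}\label{thm:tech}
There are absolute constants $c_0,\theta_0>0$ such that the following holds for
all sufficiently large even $K$. Let $t_1=1/2+\theta_0K^{-1/2}$ and
$t_2=1/2+2\theta_0K^{-1/2}$. Then every fluid limit of $\cR_2$, $\cR_3$ or any
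$\cR_\sigma$ satisfies
\[
c_0K^{-1/2}(8/42)^j\le T_{K_j}(t)\le4\cdot3^{-j}
\qquad\text{for all $j\ge1$ and $t\in[t_1,t_2]$.}
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:gap}}
Since $42/8<8^{4/5}$ and $3>8^{1/2}$, Theorem~\ref{thm:tech} gives $c,C>0$ such
that every fluid limit satisfies $2ck^{-4/5}\le T_k(t)\le Ck^{-1/2}/2$ for all
$k$ and all $t\in[t_1,t_2]$. Any sequence of typical outcomes has a subsequence
converging to a fluid limit, so the stated bounds on $N_{\ge k}$ hold whp.

The lower bound is incompatible with the exponential tail in
Theorem~\ref{thm:RW}, so $\tb\le t_1$. For every $k$ we have
$L_1\le\max\{k,N_{\ge k}\}$, so the upper bound gives $L_1(G_{t_2n})/n\pto0$.
Hence
\begin{equation}\label{eq:order}
\tb\le t_1<t_2\le\tc
\end{equation}
for all three rules. For $\ell>3$, use $\cR_3$ and ignore the extra vertices.
\qed

\subsection{Proof of Theorem~\ref{thm:tech}}
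Fix one of the rules and one of its fluid limits. Let $\theta\ge1$ and
$t_2=1/2+\theta K^{-1/2}$; we choose $\theta$ at the end. We consider only
$t\le t_2$, and assume that $K$ is large in terms of $\theta$, so that $t_2\le1$.
The letters $c,C$ denote positive absolute constants, and $C_\theta$ denotes a
constant depending only on $\theta$; their values may change from line to line.
By the \emph{number} of steps of some kind up to time $t$ we mean the integral
over $[0,t]$ of their probability under $q$. The \emph{mass} of a set of sizes is
the sum of $\rho_k$ over that set.

\subsubsection{One-step estimates}
\begin{lemma}\label{lem:step}
There are measurable functions $w$ and $\kappa$ of $t$, with
$1\le w\le1+4T_{K/2}$ and $1\le\kappa\le3$, such that the following hold.
\begin{enumerate}
\item[(i)] For $k<K$ we have
$\rho_k'\ge kw\bigl(\sum_{a+b=k}\rho_a\rho_b-2\rho_k\bigr)$.
\item[(ii)] For each preferred pair $a\le b$, the probability of a regular step
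with $(A,B)=(a,b)$ is $\kappa\rho_a^2$ if $a=b$, and $2\kappa\rho_a\rho_b$
otherwise.
\item[(iii)] For all $k$ and $k'$, and any finite set $W\subseteq[k,\infty)$ of
mass $\mu$,
\begin{align}
\E_t\bigl(\min\{A,k\}\ind{B\ge k'};\,\stray\bigr)&\le C\chi_kT_{k'}^2,\label{eq:s1}\\
\E_t\bigl(\min\{A,k\}\ind{B\in W}+k\ind{A\in W};\,\stray\bigr)&\le C\mu\chi_kT_k.\label{eq:s2}
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to verify the corresponding statements about $q^n_t$. They pass to
the limit on taking weak-$*$ limits of $w$ and $\kappa$ along a further
subsequence. Let $p\le2T_{K/2}$ be the probability that a random edge is not
preferred.

For $\cR_2$, the rule gets as far as examining $e_1$ and $e_2$ with probabilities
$1$ and $p$. For $\cR_\sigma$, the probabilities for $e_1,e_2,e_3$ are $1$, $p$
and $p^2-z$, where $z$ is the probability of a flip. (In a flip neither $e_1$ nor
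$e_2$ is preferred, and we regard both as examined.) In both cases let $w=\kappa$
be the sum of these probabilities. Whether $e_i$ is examined is independent of
its ends, which gives (ii). A vertex can be an end of the added edge only if its
own edge $e_i$ is examined. So the expected number of ends of size $k$ is at most
$2w\rho_k$, and (i) follows.

For $\cR_3$ take $\kappa=1$ and $w=1+2T_K$; then (ii) is clear. Two vertices with
sizes less than $K$ are joined if they are $v_1$ and $v_2$. They are also joined
if one is $v_3$ and the remaining vertex has size at least $K$. This gives the
positive term in (i). The vertex $v_3$ is used only if $v_1v_2$ is not preferred,
which has probability at most $2T_K$. So the expected number of ends of size $k$
is at most $(2+2T_K)\rho_k\le2w\rho_k$.

Finally, in any stray step of any of the rules, some offered vertex other than
the two joined has size at least $B$. Summing over the positions of these three
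vertices gives (iii), where for the last term we use $kT_k\le\chi_k$.
\end{proof}
A preferred pair has $B<K$ or $B\le3A$. So regular steps with $B=\infty$ also
have $A=\infty$, and do not contribute to \eqref{eq:weak}.

\subsubsection{Small components}
Write $m(t)=T_K(t)$. Let $I_0(t)$ be the number of regular steps up to time $t$
with $B<K$ and $K\le A+B\le(1+\eta_{-1})K$. These steps feed the cascade.

\begin{lemma}\label{lem:small}
There is an absolute constant $c_0>0$ such that $I_0(1/2)\ge c_0K^{-3/2}$. Also,
\[
m(t_2)\le C_\theta K^{-1/2},\qquad\chi_K(t_2)\le C_\theta K^{1/2},\qquad
\int_0^{t_2}m\,dt\le C_\theta K^{-3/4}.
\]
\end{lemma}
\begin{proof}
The Erd\H os--R\'enyi densities $\rho^{\ER}_k(u)=(2ku)^{k-1}e^{-2ku}/k!$ satisfy
the relation in Lemma~\ref{lem:step}(i) with equality and with $w=1$. Let
$u(t)=\int_0^tw$. By induction on $k<K$, the difference
$d_k=\rho_k-\rho_k^{\ER}(u)$ satisfies $d_k(0)=0$ and $d_k'\ge-2kwd_k$. Hence
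\begin{equation}\label{eq:ER}
\rho_k(t)\ge\rho^{\ER}_k(u(t))\qquad\text{for $k<K$.}
\end{equation}
So for $k\le K$, $T_k(t)$ is at most the probability that a Poisson branching
process with mean $2u(t)$ has total size at least $k$. The standard bounds on
this probability give
\begin{equation}\label{eq:GW}
T_k\le C\bigl(k^{-1/2}+(u-\tfrac12)_+\bigr),\qquad\text{and}\quad
T_k\le\frac1{k(1-2u)}\ \text{ if $u<\tfrac12$.}
\end{equation}
Thus $(u-t)'\le4T_{K/2}\le C\bigl(K^{-1/2}+(t-\frac12)_++u-t\bigr)$. By
Gr\"onwall's inequality,
\[
0\le u-t\le C(K^{-1/2}+\theta^2/K)\le CK^{-1/2}.
\]
Now \eqref{eq:GW} gives $T_k(t_2)\le C_\theta k^{-1/2}$ for $k\le K$, and
$m(t)\le CK^{-3/4}$ for $t\le1/2-K^{-1/4}$. The three upper bounds follow.

For $1/2-K^{-1/2}\le t\le1/2$ we have $|u-1/2|\le CK^{-1/2}$, so \eqref{eq:ER}
and Stirling's formula give $\rho_k\ge cK^{-3/2}$ for $k<K$. There are at least
$cK^2$ pairs of even sizes in $[K/2,(1+\eta_{-1})K/2]$. So $I_0'\ge c/K$ on this
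time interval.
\end{proof}

\subsubsection{The effect of stray steps}
We divide the cascade into blocks, with block $j$ consisting of $W_{3j}$,
$W_{3j+1}$ and $W_{3j+2}$. When $j$ is understood, we write $\mu_0,\mu_1,\mu_2$
for the masses of these sets, and define
\[
P=\int_0^t\kappa\mu_0^2,\qquad Q=\int_0^t\kappa\mu_0\mu_1,\qquad
R=\int_0^t\kappa\mu_1^2,\qquad I_{j+1}=\int_0^t\kappa\mu_2^2 .
\]
By Lemma~\ref{lem:step}(ii), $P$, $R$ and $I_{j+1}$ are the numbers of regular
merges within the three sets, and $2Q$ is the number of leaks to $Z_j$. Each
merge counted by $I_j$, $j\ge1$, moves at least $K_j$ vertices into components of
size at least $K_j$. Thus
\begin{equation}\label{eq:IT}
K_jI_j\le T_{K_j}.
\end{equation}
For $j\ge1$ we measure the stray steps affecting block $j$ by
\[
Y_j(t)=\int_0^t\E_s\bigl(\min\{A,K_j\}\ind{B\ge K_{j-1}};\,\stray\bigr)\,ds,\qquad
E_j=j^2Y_j/K_j .
\]

\begin{lemma}\label{lem:cross}
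Let $j\ge1$, and let $V$ be one of $W_{3j},W_{3j+1},W_{3j+2},Z_j$. The number of
stray steps up to time $t$ in which $A\in V$, or exactly one of $B$ and $A+B$ is
in $V$, is at most $CE_j(t)$.
\end{lemma}
\begin{proof}
There are at most $Y_j/K_j$ stray steps with $A\in V$. In the others that we must
count, $B\le y<A+B$, where $y=\min V-1$ or $y=\max V$. Regular steps create only
sizes less than $2K$, sizes in the intervals $[2^iK,(1+\eta_{i-1})2^iK]$, and
sizes in the intervals $[3K_i,3.03K_i]$. So there is a $d$ with
$cK_j/j^2\le d\le K_j/20$ such that no regular step creates a size in $(y-d,y]$.

Let $\psi$ be $0$ up to $y-d$, be $1$ from $y$ onwards (including at $\infty$),
and be linear in between. Let $\varphi(k)=\psi(k)\ind{k\le y}$. Since
$\psi-\varphi$ is the indicator function of $(y,\infty]$ and $\varphi(A)\ge0$,
\[
\ind{B\le y<A+B}\le\psi(A+B)-\psi(B)-\Delta\varphi
\le d^{-1}\min\{A,K_j\}\ind{B\ge K_{j-1}}-\Delta\varphi .
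\]
Regular steps have $\Delta\varphi\le0$. As $\av\varphi_t\ge0=\varphi(1)$,
\eqref{eq:weak} shows that the total contribution of stray steps to
$\int\E_s\Delta\varphi\,ds$ is non-negative. So at most $Y_j/d\le CE_j$ stray
steps have $B\le y<A+B$.
\end{proof}

\subsubsection{The upper bound}
The next lemma says that the leak cannot be avoided. The reason is that
$W_{3j+1}$ never holds much more mass than $W_{3j}$.

\begin{lemma}\label{lem:leak}
For $j\ge1$ we have
\begin{equation}\label{eq:leak}
2I_{j+1}\le R+CE_j,\qquad R\le0.7Q+CE_j,\qquad I_{j+1}\le I_j/25+CE_j .
\end{equation}
\end{lemma}
\begin{proof}
Let $x_h\ge0$ be the sum of $\rho_k/k$ over $k\in W_{3j+h}$. By \eqref{eq:weak}
and Lemma~\ref{lem:cross}, up to errors whose total variation on $[0,t]$ is at
most $CE_j(t)$,
\begin{equation}\label{eq:bal}
x_0=I_j-2P-2Q,\qquad x_1=P-2Q-2R,\qquad x_2=R-2I_{j+1}.
\end{equation}
The last equation gives the first claim.

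Let $F=x_1-x_0/3$. Note that $\mu_h/(2^hK_j)$ lies between $x_h$ and $1.01x_h$.
So $\mu_1\le0.7\mu_0$ when $F\le0$, and $\mu_0\le1.515\mu_1$ when $F>0$. In the
latter case, the contribution of regular steps to $F'$ is at most
\[
\kappa\bigl(\tfrac53\mu_0^2-\tfrac43\mu_0\mu_1-2\mu_1^2\bigr)\le-\kappa\mu_1^2/6,
\]
because the convex function $\frac53z^2-\frac43z-2$ is less than $-1/6$ at $z=0$
and at $z=1.515$. Since $F(0)=0$, it follows that
\[
0\le\max\{F(t),0\}\le-\frac16\int_0^t\kappa\mu_1^2\ind{F>0}+CE_j .
\]
So the times with $F>0$ contribute at most $CE_j$ to $R$. The other times
contribute at most $0.7Q$, which proves the second claim.

Finally, \eqref{eq:bal} and the first two claims give
\[
I_j\ge6Q+4R-CE_j\ge12.5R-CE_j\ge25I_{j+1}-CE_j.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:upper}
For all $j\ge1$ and $t\le t_2$ we have
\begin{equation}\label{eq:upper}
I_j(t)\le3m(t)24^{-j}/K\qquad\text{and}\qquad T_{K_j}(t)\le4m(t)3^{-j}.
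\end{equation}
Furthermore, $\chi_{K_j}T_{K_j}\le C_\theta(8/9)^j$ for all $j\ge0$.
\end{lemma}
\begin{proof}
For $j=1$, \eqref{eq:upper} follows from \eqref{eq:IT} and $T_{K_1}\le m$. Suppose
that it holds up to $j$. For $0\le i\le j$, Lemma~\ref{lem:small} gives
\[
\chi_{K_i}\le\chi_K+\sum_{h<i}K_{h+1}T_{K_h}\le C_\theta K^{1/2}(8/3)^i,
\]
so $\chi_{K_i}T_{K_i}\le C_\theta K^{1/2}m(8/9)^i\le C_\theta(8/9)^i$. Thus the
last claim will follow from the induction. Using \eqref{eq:s1}, the bound
$\chi_{K_i}\le8\chi_{K_{i-1}}$ and the monotonicity of $m$, for $1\le i\le j+1$
we obtain
\begin{equation}\label{eq:Y}
Y_i(t)\le C_\theta K^{1/2}(8/9)^i3^{-i}m(t)\int_0^tm
\le C_\theta K^{-1/4}(8/9)^i3^{-i}m(t).
\end{equation}
In particular, $E_j\le C_\theta K^{-1/4}m24^{-j}/K$. Since $1/25<1/24$ and $K$ is
large, \eqref{eq:leak} now gives the required bound on $I_{j+1}$.

Let $\varphi(k)=\min\{k,9(K_{j+1}-k)\}_+$, which equals $k$ for
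$k\le0.9K_{j+1}$. Then $T_{K_{j+1}}\le1-\av\varphi$, and $1-\av\varphi_0=0$. The
only regular steps with $\Delta\varphi\ne0$ are those counted by $I_{j+1}$, and
for these $-\Delta\varphi\le1.01K_{j+1}$. Every step satisfies
$-\Delta\varphi\le10\min\{A,K_{j+1}\}\ind{B\ge K_j}$. So, by \eqref{eq:weak}
and~\eqref{eq:Y},
\[
T_{K_{j+1}}\le1.01K_{j+1}I_{j+1}+10Y_{j+1}\le4m3^{-(j+1)}.\qedhere
\]
\end{proof}

\subsubsection{The lower bound}
Set $\eps=10^{-4}$, and for $j\ge0$ let
\[
J_j=c_0K^{-3/2}42^{-j},\qquad
\delta_j=\frac2{\eps^2K_j^2J_j}=\frac2{\eps^2c_0}K^{-1/2}(42/64)^j .
\]

\begin{lemma}\label{lem:lower}
Let $j\ge0$. If $I_j(t)\ge J_j$ and $t+\delta_j\le t_2$, then
$I_{j+1}(t+\delta_j)\ge J_{j+1}$.
\end{lemma}
\begin{proof}
Let $H=J_j+P+R+I_{j+1}$, so that $H'\ge\mu_0^2+\mu_1^2+\mu_2^2$. There is a time
$t'\in[t,t+\delta_j]$ at which
\begin{equation}\label{eq:quiet}
\mu_0^2+\mu_1^2+\mu_2^2\le(\eps K_jH)^2 .
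\end{equation}
Indeed, otherwise $1/H\le1/J_j$ would decrease by at least
$\eps^2K_j^2\delta_j=2/J_j$ over this interval. From now on all quantities are
evaluated at $t'$, and we write $e=\eps H$.

Let $i=3j+h$ with $h\in\{0,1,2\}$. Define $\varphi$ to be $1$ on
$[2^iK,(1+\eta_{i-1})2^iK]$, to decrease linearly to $0$ at $(1+\eta_i)2^iK$, and
to vanish elsewhere. The sloping part has length $d$, where
$cK_j/(j+1)^2\le d\le K_j$. Every step satisfies
\[
\Delta\varphi\ge-\ind{A\in W_i}-d^{-1}\min\{A,d\}\ind{B\in W_i}.
\]
By \eqref{eq:s2}, Lemma~\ref{lem:upper} and the Cauchy--Schwarz inequality, stray
steps therefore reduce $\av\varphi$ by a total of at most
\[
\frac{C(j+1)^2}{K_j}\int_0^{t'}\mu_h\chi_{K_j}T_{K_j}
\le\frac{C_\theta\sqrt H}{K_j}\le e .
\]
The last inequality holds since $K_j^2H\ge K_j^2J_j\ge c_0K^{1/2}$. Also,
$\av\varphi\le\mu_h/K_j\le e$ by \eqref{eq:quiet}. The merges counted by $I_j$,
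$P$ and $R$ (for $h=0,1,2$, respectively) create components with $\varphi=1$, and
each component consumed has $\varphi\le1$. So \eqref{eq:weak} gives
\[
J_j\le2P+2Q+2e,\qquad P\le2Q+2R+2e,\qquad R\le2I_{j+1}+2e .
\]
Since $2\mu_0\mu_1\le\mu_0^2/3+3\mu_1^2$, we have $2Q\le P/3+3R$. Hence
$P\le7.5R+3e$, and so
\[
J_j\le20.5R+9e\le41I_{j+1}+50e,\qquad H\le59I_{j+1}+70e .
\]
As $e=\eps H$, the second inequality gives $e\le60\eps I_{j+1}$. The first then
gives $J_j\le42I_{j+1}$.
\end{proof}

\subsubsection{Completing the proof}
Define $\theta_0$ by $\sum_{j\ge0}\delta_j=\theta_0K^{-1/2}$. This is an absolute
constant, and we may assume that $c_0\le1$, so $\theta_0\ge1$. Take
$\theta=2\theta_0$. Lemma~\ref{lem:small} gives $I_0(1/2)\ge J_0$, so
Lemma~\ref{lem:lower} yields
\begin{equation}\label{eq:lower}
I_j(t_1)\ge c_0K^{-3/2}42^{-j}\qquad\text{for all $j\ge0$.}
\end{equation}
With \eqref{eq:IT}, this proves the lower bound in Theorem~\ref{thm:tech}. The
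upper bound follows from \eqref{eq:upper}. \qed

\section{Failure of convergence before $\tc$}\label{sec:nonconv}
In this section we prove Theorem~\ref{thm:nonconv} using the rules $\cR_\sigma$.
Flips make the components with sizes in $Z_j$ copy the parity of those in
$Z_{j+1}$, reversing it if $\sigma_j=1$. Copying is faster at higher levels, so
information from arbitrarily high levels reaches a fixed level in bounded time.
A fixed level can thus detect how many ones of $\sigma$ lie at sizes that the
graph is large enough to reach.

We fix $K$ as in Theorem~\ref{thm:tech}. Constants, and the meaning of `large
$j$', may now depend on $K$, but not on $\sigma$ or on the fluid limit. Write
$\nu_j$ for the mass of $Z_j$, and $Q_j$ for the function $Q$ of block $j$.

\begin{lemma}\label{lem:Z}
For any $\sigma$ and all large $j$, we have $\nu_j\ge K_jQ_j\ge c(8/42)^j$ on
$[t_1,t_2]$, and the negative variation of $\log\nu_j$ on this interval is at
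most $1$.
\end{lemma}
\begin{proof}
A fallback with $B\ge k$ requires four vertices with sizes at least $k$, so it
has probability at most $15T_k^4$. A flip with $B\ge k$ has $A=1$ and probability
at most $T_k^2$. So \eqref{eq:upper} gives
$Y_j(t_2)\le C(8^j81^{-j}+9^{-j})\le C9^{-j}$, and hence
$E_j(t_2)\le Cj^272^{-j}$. By \eqref{eq:leak} and \eqref{eq:lower}, it follows
that $Q_j(t_1)\ge c42^{-j}$ for large $j$.

By Lemma~\ref{lem:cross}, $\sum_{k\in Z_j}\rho_k/k\ge2Q_j-CE_j\ge Q_j$ on
$[t_1,t_2]$, which gives the first claim. Only the steps counted in that lemma
can decrease $\nu_j$. So the negative variation of $\nu_j$ is at most
$CK_jE_j\le Cj^29^{-j}$, which is less than $c(8/42)^j$ for large $j$.
\end{proof}

Suppose now that $\sigma$ has finitely many ones, and let $\pi_j\in\{0,1\}$ be
the parity of $\sum_{i\ge j}\sigma_i$. Call a size in $Z_j$ \emph{wrong} if its
parity is not $\pi_j$. Let $f_j$ be the fraction of the mass $\nu_j$ that is
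carried by wrong sizes.

\begin{lemma}\label{lem:copy}
There is a $j_0$ such that, for every $\sigma$ with finitely many ones and every
fluid limit, the average of $f_{j_0}$ over $[t_1,t_2]$ is at most $1/10$.
\end{lemma}
\begin{proof}
We first claim that in the graph process only flips create odd components of
size at least $K$. Fallbacks create even sizes, and so do regular merges of two
sizes less than $K$ whose sum is at least $K$. Flips never create sizes in any
$W_i$. By induction, all components with sizes in the $W_i$ are therefore even,
and the claim follows. Beyond the last one of $\sigma$, a flip at level $j$
requires an existing odd component in $Z_j\cup Z_{j+1}$. So no odd component ever
appears at these levels, and $f_j=0$ for all such $j$.

Let $j$ be large, and let $y_j\le\nu_j/K_j$ be the sum of $\rho_k/k$ over the
wrong $k\in Z_j$. Given $c_1\in Z_j$, $c_2=1$ and $c_3\in Z_{j+1}$, a flip occurs
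if and only if exactly one of $c_1$ and $c_3$ is wrong. If $c_1$ is wrong, the
flip removes a wrong component from $Z_j$. If $c_3$ is wrong, it adds at most
one. The only other steps that can add one are leaks to $Z_j$ and fallbacks with
$B\ge K_j$. Since $f_j(1-f_{j+1})-(1-f_j)f_{j+1}=f_j-f_{j+1}$, we obtain
\[
y_j'\le-\rho_1\nu_j\nu_{j+1}(f_j-f_{j+1})+2Q_j'+15T_{K_j}^4 .
\]
We multiply by $\omega=1/(\nu_j\nu_{j+1})$ and integrate over $[t_1,t_2]$. By
Lemma~\ref{lem:Z}, both $\omega y_j$ and $\omega Q_j$ are at most
$1/(K_j\nu_{j+1})\le C(42/64)^j$, and the positive variation of $\log\omega$ is
at most $2$. Integrating by parts in the first estimate, we therefore have
\begin{align*}
-\int\omega y_j'&\le(\omega y_j)(t_1)+\int\omega y_j(\log\omega)'\le C(42/64)^j,\\
\int\omega Q_j'&\le C(42/64)^j\log\frac{Q_j(t_2)}{Q_j(t_1)}\le Cj(42/64)^j,\\
\int\omega T_{K_j}^4&\le C(42/8)^{2j}81^{-j}\le C(42/64)^j .
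\end{align*}
Thus $\int\rho_1(f_j-f_{j+1})\le Cj(42/64)^j$. By \eqref{eq:ER} we have
$\rho_1\ge c$. Summing over $j\ge j_0$ gives
$\int f_{j_0}\le C\sum_{j\ge j_0}j(42/64)^j$, which is at most $(t_2-t_1)/10$ if
$j_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonconv}]
Among the vertices of $G_{tn}$ in components with sizes in $Z_{j_0}$, consider
the proportion in odd components (taken to be $0$ if there are no such
vertices). Let $X_n$ be the average of this proportion over $t\in[t_1,t_2]$. If
$\sigma$ has finitely many ones, then Lemmas~\ref{lem:Z} and~\ref{lem:copy},
applied to all fluid limits, show that $|X_n-\pi_{j_0}|<1/5$ whp.

Let $\sigma^{(1)}$ have a single one, in position $j_0$. Suppose that
$\sigma^{(i)}$ has been defined and has $i$ ones. Choose $n_i$, larger than all
previous choices, so that for this sequence $X_{n_i}$ is within $1/5$ of the
parity of $i$ with probability at least $3/4$. Form $\sigma^{(i+1)}$ by adding a
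one in a position $j$ beyond the existing ones with $K_j>n_i$.

Let $\sigma$ be the limit of these sequences. On $n_i$ vertices the rules given
by $\sigma$ and $\sigma^{(i)}$ coincide. So for $\cR_\sigma$ we have
$\Pr(X_{n_i}>4/5)\ge3/4$ for odd $i$, and $\Pr(X_{n_i}<1/5)\ge3/4$ for even $i$.

Suppose that $N_k(G_{tn})/n$ converged in probability to a constant for every
$k\in Z_{j_0}$ and every $t\in(t_1,t_2)$. By Lemma~\ref{lem:Z} the limits would
have a positive sum over $k$. By bounded convergence, $X_n$ would then converge
in probability to a constant, which it does not. So convergence fails for some
$k$ and some $t<t_2$. Since $t_2\le\tc$ by \eqref{eq:order}, the proof is
complete.
\end{proof}

\end{document}
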